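\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\usepackage[margin=2.8cm]{geometry}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\R{\mathbb R}
\newcommand\Sp{\mathbb S}
\newcommand\G{\mathscr G}
\newcommand\vd{\mathrm d}
\newcommand\e{\mathrm e}
\newcommand\eps{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\id}{id}

\begin{document}

\title{\bf\Large Riemannian manifolds with the Sobolev constants\\
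and the isoperimetric profile of the round sphere
\footnotetext{\hspace{-0.35cm} 2020 {\it Mathematics Subject Classification}.
Primary: 53C21; Secondary: 46E35, 49Q20, 53C24.\endgraf
{\it Key words and phrases}. Sharp Sobolev inequality, maximal diameter,
isoperimetric profile, symmetrization, scalar curvature.}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
On a closed connected Riemannian manifold of dimension $n\ge3$, the Sobolev
inequality with the constants of the unit sphere forces the diameter to be at
most $\pi$. Bakry and Ledoux (1996), who proved this, asked whether equality
characterizes the round sphere. We give real-analytic counterexamples in every
dimension, and show that equality does force the manifold to be homeomorphic to
a sphere. We then prove that no topological restriction remains below the
extremal diameter: every closed connected manifold of dimension $n\ge3$ carries
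smooth metrics with the volume and the exact isoperimetric profile of the unit
sphere, and with diameter arbitrarily close to $\pi$. In particular, every such
manifold has a metric for which both constants in the critical Sobolev
inequality take their smallest possible values.
\end{abstract}

\section{Introduction}

Let $(M,g)$ be a closed connected Riemannian manifold of dimension $n\ge3$, and
let $V$ be the volume of the unit sphere $\Sp^n$. If $\Ric\ge n-1$, then the
L\'evy--Gromov inequality \cite{Gromov} gives
\begin{equation}\label{LG}
 \frac{I_g\big(s\vol(M,g)\big)}{\vol(M,g)}\ge\frac{I(sV)}{V},\quad s\in[0,1],
\end{equation}
and the Sobolev inequality of Ilias \cite{Ilias}, due to Aubin \cite{Aubin} on
the sphere, gives
\begin{equation}\label{Sob}
 \Big(\int_M|u|^{\frac{2n}{n-2}}\,\vd\mu\Big)^{\frac{n-2}n}
 \le\int_Mu^2\,\vd\mu+\frac4{n(n-2)}\int_M|\nabla u|^2\,\vd\mu,\quad u\in H^1(M).
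\end{equation}
Here and below,
\begin{enumerate}[1.]
\item $\mu$ is the Riemannian measure normalized to have mass one;
\item $|E|_g$ and $P_g(E)$ are the volume and the perimeter of a set $E\subset M$;
\item $I_g(v):=\inf\{P_g(E)\colon|E|_g=v\}$ is the isoperimetric profile of
$(M,g)$, and $I$ is that of $\Sp^n$.
\end{enumerate}
Under the same curvature bound, Myers' theorem yields $\diam(M,g)\le\pi$, and by
Cheng's theorem \cite{Cheng} equality holds only for $\Sp^n$.

Bakry and Ledoux \cite{BL} discovered that \eqref{Sob} alone, without any
assumption on the curvature, implies $\diam(M,g)\le\pi$. When the diameter
equals $\pi$, they showed that \eqref{Sob} has non-constant extremal functions
of the same form as on the sphere. This led them to ask whether Cheng's theorem
survives as well (see also \cite[Chapter 3]{Ledoux}):
\begin{quote}\it
Is an $n$-dimensional manifold which satisfies \eqref{Sob} and has diameter
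$\pi$ isometric to $\Sp^n$?
\end{quote}
Their theorem has recently been used in \cite{ALLSW} to obtain the optimal
diameter bound for positive Yamabe metrics.

A broader problem is to determine what the sharp inequalities \eqref{LG} and
\eqref{Sob} say about $M$. Both can be achieved on any manifold by shrinking the
metric, so the scale has to be fixed through the diameter or the volume. If
$\vol(M,g)=V$, then both constants in \eqref{Sob} are the smallest that any
closed manifold allows; this is the extreme case in the theory of best constants
described in \cite{Hebey}. Flexibility is known for quantities which involve a
single scale. Colbois and Dodziuk \cite{CD} made the first eigenvalue
arbitrarily large at fixed volume, and Papasoglu and Swenson \cite{PS}
constructed three-spheres of bounded volume and diameter which cannot be
bisected by a surface of bounded area. These results do not give the sharp
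inequality at small volumes. In the direction of rigidity, Grimaldi, Nardulli
and Pansu \cite{GNP} proved, under additional hypotheses, that a real-analytic
manifold with a smooth profile is homeomorphic to a sphere.

In this paper we answer the question of Bakry and Ledoux, and we show that the
sharp inequalities carry no topological information unless the diameter is
exactly $\pi$. First, for every $n\ge3$ there are real-analytic metrics on
$\Sp^n$ of non-constant curvature which satisfy \eqref{Sob} and have diameter
$\pi$, whereas every manifold with these two properties is homeomorphic to
$\Sp^n$ (Theorem~\ref{thm-diam}). Second, for \emph{every} closed connected
manifold $M$ of dimension $n\ge3$ and every $\eps>0$, there is a smooth metric
$g$ on $M$ such that
\begin{equation}\label{main}
 \vol(M,g)=V,\qquad I_g(v)=I(v)\ \text{ for all }v\in[0,V],\qquad
 \diam(M,g)\ge\pi-\eps
\end{equation}
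(Theorem~\ref{thm-main}). Such a metric satisfies \eqref{Sob}, and it gives
equality in \eqref{LG} for every $s$.

Since \eqref{main} is an equality at every volume, its proof cannot tolerate any
loss. We use a deformation which is exactly compatible with symmetrization: the
parallels of a space form are sheared against each other by a volume-preserving
flow. A first shear lowers the scalar curvature in a small ball, which makes
room for the topology of $M$. Further shears, rapidly oscillating and pointing
in $n$ different directions, then make it too expensive for a hypersurface to
cut through the inserted piece.

Section 2 contains the two isoperimetric estimates on which the paper rests.
The maximal diameter problem is solved in Section 3, the metrics satisfying
\eqref{main} are constructed in Section 4, and Section 5 gives the consequences
for functional inequalities.

\section{Isoperimetric estimates}

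All metrics are smooth. Put $\alpha:=(n-1)/n$ and $c_n:=n\omega_n^{1/n}$, where
$\omega_n$ is the volume of the unit ball of $\R^n$. We refer to \cite{Maggi}
for sets of finite perimeter, and use the following conventions and standard
facts.

\begin{enumerate}[1.]
\item Sets are taken modulo null sets, and $E_k\to E$ means convergence of the
indicator functions in $L^1$. We say that $E$ \emph{meets} $O$ if $E\cap O$ has
positive volume, and that $E$ \emph{avoids} $O$ otherwise. The perimeter is
\begin{equation}\label{dual}
 P_g(E)=\sup\Big\{\int_E\dv Y\,\vd\!\vol_g\colon
 Y\text{ a smooth vector field},\ |Y|_g\le1\Big\}.
\end{equation}

\item If $d$ is $1$-Lipschitz and $m(s):=|E\cap\{d<s\}|_g$, then for almost
every $s$,
\begin{equation}\label{split}
 P_g\big(E\cap\{d<s\}\big)+P_g\big(E\setminus\{d<s\}\big)\le P_g(E)+2m'(s).
\end{equation}

\item The profile $I$ is realized by geodesic balls. It is concave and satisfies
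$I(V-v)=I(v)$. The ratio $I(v)/v^\alpha$ is strictly decreasing with limit $c_n$
at $0$, and
\begin{equation}\label{Iexp}
 r^{1-n}I(\omega_nr^n)=n\omega_n-\frac{n(n-1)\,\omega_n}{2(n+2)}\,r^2+O(r^4).
\end{equation}

\item A family of metrics on a closed connected manifold is \emph{comparable} if
$C^{-1}g_*\le g\le Cg_*$ for a fixed metric $g_*$ and a fixed constant $C$. It
is \emph{tame} if it is also bounded in $C^2$. In a comparable family, sequences
of sets with bounded perimeter have convergent subsequences, and
\begin{equation}\label{rough}
 P_g(E)\ge c\min\{|E|_g,|M\setminus E|_g\}^\alpha
\end{equation}
with a uniform constant $c>0$. Diameters of subsets are measured with $g_*$.
\end{enumerate}
The inequality that we want to establish is
\begin{equation}\label{iso}
 P_g(E)\ge I(|E|_g).
\end{equation}

\subsection{Isoperimetric estimate: sheared metrics}

Write the metric of $\Sp^n$ or $\R^n$ as $g_0=\vd t^2+f(t)^2\gamma$ on
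$J\times N$, where $(J,N,f)$ is $((0,\pi),\Sp^{n-1},\sin)$ or
$(\R,\R^{n-1},1)$, and $\gamma$ is the standard metric of $N$. Let
$X=(X_t)_{t\in\bar J}$ be a smooth family of divergence-free vector fields on
$N$. We define the \emph{sheared metric} $g_X$ by requiring that
\[
 Y\mapsto Y+\vd t(Y)X
\]
be an isometry from $g_0$ to $g_X$ on each tangent space. This map is unipotent,
so $g_X$ has the same volume measure as $g_0$. In the Euclidean case we assume
that $X$ has compact support in $\R^n$. In the spherical case we assume that
$g_X$ extends to a smooth metric on $\Sp^n$, which is automatic if $X$ vanishes
near the poles.

\begin{theorem}[Sheared metrics]\label{thm-shear}
Let $g_X$ be as above.
\begin{enumerate}[\rm(i)]
\item On $\R^n$, every bounded set $E$ satisfies
$P_{g_X}(E)\ge c_n|E|^\alpha$.
\item On $\Sp^n$, we have $I_{g_X}=I$ and $\diam(\Sp^n,g_X)=\pi$, and
\begin{equation}\label{scal}
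 \Scal_{g_X}=n(n-1)-\tfrac14|\mathcal L_{X_t}\gamma|_\gamma^2 .
\end{equation}
\end{enumerate}
\end{theorem}

The proof adapts Schwarz symmetrization in warped products, for which see
\cite{MHH}. The point is that the argument does not depend on how neighbouring
slices are identified, provided the identification preserves volume.

\begin{proof}
Let $\phi_t$ be the flow of $X_t$ with $\phi_0=\id$. The map
$(t,y)\mapsto(t,\phi_t(y))$ pulls $g_X$ back to
\[
 g=\vd t^2+f(t)^2\gamma_t,\qquad\gamma_t:=\phi_t^*\gamma .
\]
Each $\gamma_t$ is isometric to $\gamma$ and has the same volume measure.
Moreover, $\gamma_s\le\e^{2C|s-t|}\gamma_t$ for some constant $C$.

By approximation, it suffices to consider a compact domain $E$ with smooth
boundary. Let $E_s\subset N$ be its slice at level $s$. Let $E^*$ be the set
whose slice $E_s^*$ is the $\gamma$-ball about a fixed point of $N$ with the same
measure as $E_s$ (empty if this measure is zero). Then $|E^*|=|E|$.

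Fix $r>0$. For given $s,t\in J$, the $g_0$-distance from $(s,y')$ to $(t,y)$ is
a continuous increasing function of $d_\gamma(y,y')$. So there is
$R(s,t)\in[0,\infty]$ such that this distance is less than $r$ exactly when
$d_\gamma(y,y')<R(s,t)$. Let $A$ be the open $r$-neighbourhood of $E^*$ for
$g_0$. Its slice $A_t$ is the union over $s$ of the open
$R(s,t)$-neighbourhoods of $E_s^*$. These are concentric balls, so the measure
of $A_t$ is the supremum of their measures.

Now let $B$ be the open $\e^{Cr}r$-neighbourhood of $E$ for $g$, and fix $t$.
The metric $\vd\tau^2+f(\tau)^2\gamma_t$ on $J\times N$ is isometric to $g_0$.
Hence, if $d_{\gamma_t}(y,y')<R(s,t)$, the points $(s,y')$ and $(t,y)$ are
joined by a curve of length less than $r$ for this metric. The curve stays in
$\{|\tau-t|<r\}$, so its $g$-length is less than $\e^{Cr}r$. Thus, for every
$s$, the slice $B_t$ contains the $R(s,t)$-neighbourhood of $E_s$ in
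$(N,\gamma_t)$.

In $\Sp^m$ and $\R^m$, balls minimize the volume of neighbourhoods among sets of
given volume. Applied in $(N,\gamma_t)$, this gives $|B_t|\ge|A_t|$, and hence
$|B|\ge|A|$. Applied to $g_0$, it shows that $|A|$ is at least the volume of the
$r$-neighbourhood of a ball of volume $|E|$. Subtract $|E|$, divide by $r$ and
let $r\downarrow0$. This proves (i), and $I_{g_X}\ge I$ in (ii).

On the sphere, the sets $\{t<s\}$ have the same volume and perimeter as for
$g_0$, so $I_{g_X}=I$. Since $|\vd t|_g=1$, the poles are at distance at least
$\pi$. Following the curves $y=\text{const}$, any two points are joined through
one of the poles by a path of length at most $\pi$. So the diameter is $\pi$.

Finally, the slices have shape operator $(f'/f)\id+S$, where
$S=\frac12\gamma_t^{-1}\partial_t\gamma_t$ is trace-free. Their intrinsic scalar
curvature and their mean curvature $H$ are thus the same as for $g_0$. The
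identity
$\Scal=\Scal_{\rm slice}-2\partial_tH-H^2-|(f'/f)\id+S|^2$ gives
$\Scal_g=n(n-1)-|S|^2$, which is \eqref{scal}.
\end{proof}

\subsection{Isoperimetric estimate: small volumes}

Druet \cite{Druet} proved that a strict upper bound on the scalar curvature
implies the corresponding isoperimetric comparison for small sets. We need a
version which is uniform in tame families and requires the curvature bound only
on a part of the manifold.

\begin{theorem}[Small volumes]\label{thm-small}
Let $\G$ be a tame family of metrics of volume at least $V$ on $M$, and let
$O\subset M$ be open. Assume that for all $g\in\G$,
\begin{enumerate}[\rm(a)]
\item every set of volume at most $V/2$ which avoids $O$ satisfies \eqref{iso};
\item $\Scal_g\le n(n-1)-\delta$ on a fixed neighbourhood of $\bar O$, for a
fixed $\delta>0$.
\end{enumerate}
Then there is $v_0\in(0,V/2]$ such that $P_g(E)>I(|E|_g)$ whenever $g\in\G$,
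$E$ meets $O$ and $|E|_g\le v_0$.
\end{theorem}

We divide the proof into two lemmas, which will also be used separately.

\begin{lemma}\label{lem-loc}
Let $\G$ be a comparable family of metrics of volume at least $V$ satisfying
{\rm(a)}. There is a constant $C$ with the following property. If $g\in\G$,
$v_0\le V/2$, and some set $E$ meeting $O$ satisfies $|E|_g\le v_0$ and
$P_g(E)\le I(|E|_g)$, then there is such a set with $\diam E\le C|E|_g^{1/n}$.
\end{lemma}

\begin{proof}
Let $\lambda\le1$ be the infimum of $P_g(E)/I(|E|_g)$ over $0<|E|_g\le v_0$. If
$\lambda=1$, the given set is a minimizer. If $\lambda<1$, the volumes in a
minimizing sequence stay away from zero, because $I_g(v)\sim c_nv^\alpha$ as
$v\to0$ by \cite{BM}. A minimizer then exists, and it meets $O$ by (a).

Let $E$ be a minimizer meeting $O$, let $v=|E|_g$, and let $x$ be a density
point of $E$. Write $|E\cap B(x,s)|_g=v\tau(s)$, so that $\tau(s)>0$ for $s>0$.
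By \eqref{split}, minimality and the monotonicity of $I(v)/v^\alpha$,
\[
 2v\tau'\ge\lambda\big(I(\tau v)+I((1-\tau)v)-I(v)\big)
 \ge P_g(E)\big(\tau^\alpha+(1-\tau)^\alpha-1\big).
\]
By \eqref{rough}, $P_g(E)\ge cv^\alpha$. Since
$\int_0^1(\tau^\alpha+(1-\tau)^\alpha-1)^{-1}\vd\tau<\infty$, it follows that
$\tau(s)=1$ for $s\ge Cv^{1/n}$.
\end{proof}

\begin{lemma}\label{lem-blow}
Let $\G$ be a tame family satisfying {\rm(b)}. For every $C$ there is $v_1>0$
such that $P_g(E)>I(|E|_g)$ whenever $g\in\G$, $E$ meets $O$, $|E|_g\le v_1$ and
$\diam E\le C|E|_g^{1/n}$.
\end{lemma}

\begin{proof}
Suppose that $(g_k,E_k)$ are counterexamples with $|E_k|_{g_k}=\omega_nr_k^n$
and $r_k\to0$. A quadratic change of coordinates about a point of $E_k\cap O$
makes $g_k$ Euclidean to first order at the origin and keeps its second
derivatives bounded. After dilation by $1/r_k$, the metric becomes
$\delta_{ij}+r_k^2(h_k)_{ij}$, where $h_k$ is bounded in $C^2_{\rm loc}(\R^n)$.
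The sets become uniformly bounded sets $F_k\subset\R^n$. With Euclidean volume,
perimeter and normal $\nu$,
\begin{align*}
 \omega_n&=|F_k|+\frac{r_k^2}2\int_{F_k}\tr h_k+O(r_k^4),\\
 r_k^{1-n}P_{g_k}(E_k)&=P(F_k)+\frac{r_k^2}2\int_{\partial^*F_k}
 \big(\tr h_k-h_k(\nu,\nu)\big)+O(r_k^4).
\end{align*}
Here $|F_k|\to\omega_n$ and $\limsup P(F_k)\le n\omega_n$. Along a subsequence,
$F_k$ therefore converges to a unit ball $B=B(x_0,1)$ with $P(F_k)\to P(B)$, and
$h_k$ converges locally uniformly. Using $P(F_k)\ge c_n|F_k|^\alpha$ and
Reshetnyak's continuity theorem, we obtain
\[
 r_k^{1-n}P_{g_k}(E_k)\ge n\omega_n+\frac{r_k^2}2
 \Big[\int_{\partial B}\big(\tr h_k-h_k(\nu,\nu)\big)-(n-1)\int_B\tr h_k\Big]
 +o(r_k^2).
\]
Let $\psi=(1-|x-x_0|^2)/2$. After two integrations by parts, the bracket equals
\[
 -\int_B\psi\,\big(\partial_i\partial_j(h_k)_{ij}-\Delta\tr h_k\big)\,\vd x
 =-\int_B\psi(x)\Scal_{g_k}(r_kx)\,\vd x+o(1).
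\]
Since $\int_B\psi=\omega_n/(n+2)$, assumption (b) and \eqref{Iexp} give
$P_{g_k}(E_k)>I(\omega_nr_k^n)$ for large $k$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-small}]
Take $C$ from Lemma \ref{lem-loc} and then $v_1$ from Lemma \ref{lem-blow}, and
put $v_0=\min\{v_1,V/2\}$.
\end{proof}

\section{The maximal diameter problem}

We recall how the profile controls Sobolev inequalities \cite{BM,Ilias}. If
$\vol(M,g)=V$ and $I_g\ge I$, then the symmetric decreasing rearrangement $u^*$
on $\Sp^n$ of a function $u\in H^1(M)$ has the same distribution as $u$, and
\begin{equation}\label{PS}
 \int_{\Sp^n}|\nabla u^*|^2\le\int_M|\nabla u|^2 .
\end{equation}
In particular, $(M,g)$ then satisfies \eqref{Sob}.

\begin{theorem}[Maximal diameter]\label{thm-diam}
Let $n\ge3$.
\begin{enumerate}[\rm(i)]
\item Arbitrarily $C^\infty$-close to the round metric of $\Sp^n$, there are
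real-analytic metrics of non-constant scalar curvature which have diameter
$\pi$, volume $V$ and profile $I$, and hence satisfy \eqref{Sob}.
\item If a closed connected $n$-manifold $(M,g)$ satisfies \eqref{Sob} and has
diameter $\pi$, then $M$ is the union of two discs glued along their boundaries.
In particular, it is homeomorphic to $\Sp^n$.
\end{enumerate}
\end{theorem}

Part (ii) rests on the analysis of the equality case by Bakry and Ledoux
\cite{BL}. We give a proof, along their lines, of the statement that we need.

\begin{lemma}\label{lem-BL}
Under the assumptions of {\rm(ii)}, there is $\varphi\in C^\infty(M)$ with
$|\nabla\varphi|^2=1-\varphi^2$ and $\Delta\varphi=-n\varphi$.
\end{lemma}

\begin{proof}
Let $\rho$ be the distance from an endpoint of a diameter, and choose $c$ such
that $\varphi=\cos(\rho+c)$ has mean zero. The range of $\rho$ is $[0,\pi]$, so
after replacing $c$ by $c+\pi$ if necessary, $\varphi(x_0)=-1$ for some $x_0$.
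We have $|\nabla\varphi|^2=1-\varphi^2$ almost everywhere. For $z>1$ put
\[
 \beta=\frac{n-2}n,\qquad m_j=\int_M(z+\varphi)^{-j}\,\vd\mu,\qquad
 G=\frac2n\,m_{n-2}+2\beta z\,m_{n-1}.
\]
Then $\vd G/\vd z=-2\beta(n-1)z\,m_n$, and \eqref{Sob} for
$u=(z+\varphi)^{1-n/2}$ reads $m_n^\beta+\beta(z^2-1)m_n\le G$. Write
\[
 z^2-1=\e^{-\tau},\qquad m_n=\e^{n\tau/2}\xi(\tau),\qquad
 G=(1+\beta)\,\e^{(n-2)\tau/2}y(\tau).
\]
The two relations become
\[
 y'=\frac{n-2}2(\xi-y),\qquad q(\xi):=\frac{\xi^\beta+\beta\xi}{1+\beta}\le y .
\]
Hence $y'\le b(y):=\frac{n-2}2(q^{-1}(y)-y)$. Here $b(1)=0$, $b'(1)=\frac12$,
$b<0$ on $(0,1)$, and $b(y)=-\frac{n-2}2y+O(y^{1/\beta})$ as $y\to0$.

Since $\varphi$ has mean zero, $y=1+O(\e^\tau)$ as $\tau\to-\infty$. Near
$-\infty$ the function $\e^{-2\tau/3}(y-1)_+$ is therefore non-increasing and
has limit $0$. So $y\le1$ there, and then everywhere by comparison.

Suppose that $y<1$ somewhere. By comparison, $y$ then tends to $0$ exponentially
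as $\tau\to\infty$. The expansion of $b$ gives $y=O(\e^{-(n-2)\tau/2})$, so $G$
stays bounded as $z\downarrow1$. This is impossible, because
$1+\varphi\le\frac12d(x_0,\cdot)^2$ implies
$\int(1+\varphi)^{1-n}\vd\mu=\infty$.

Thus $y\equiv\xi\equiv1$, and $u$ gives equality in \eqref{Sob}. It is a positive
Lipschitz weak solution of
\[
 -\frac4{n(n-2)}\Delta u+u=(z^2-1)\,u^{\frac{n+2}{n-2}},
\]
so $u$ and $\varphi$ are smooth. Substituting $u=(z+\varphi)^{1-n/2}$ gives
$\Delta\varphi=-n\varphi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-diam}]
(i) Use coordinates $x_0,\dots,x_n$ on $\R^{n+1}$, with $x_0=\cos t$ on $\Sp^n$.
Let $K=x_1\partial_2-x_2\partial_1$ and $X=\lambda(\sin t)\,x_3K$, where
$\lambda\ne0$. On each slice, $K$ is a Killing field and $Kx_3=0$. So $X$ is
divergence-free, and it is not a Killing field. As
$(\sin t)\,\partial_t=-\nabla x_0$ for the round gradient, the dual metric is
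\[
 g_X^{-1}=g_0^{-1}-\lambda x_3\,(\nabla x_0\otimes K+K\otimes\nabla x_0)
 +\lambda^2(1-x_0^2)\,x_3^2\,K\otimes K .
\]
This tensor is real-analytic on $\Sp^n$, equals $g_0^{-1}$ at the poles, and
tends to $g_0^{-1}$ as $\lambda\to0$. The claim follows from
Theorem~\ref{thm-shear}\,(ii).

(ii) Let $\varphi$ be as in Lemma \ref{lem-BL}. At a critical point we have
$\varphi=\pm1$, and differentiating $|\nabla\varphi|^2=1-\varphi^2$ twice gives
$(\Hess\varphi)^2=-\varphi\Hess\varphi$. So each eigenvalue of the Hessian is
$0$ or $-\varphi$. Their sum is $-n\varphi$, so every critical point is a
non-degenerate extremum. The complement of this finite set is connected, and the
gradient flow identifies it with $(-1,1)\times\{\varphi=0\}$. Hence the regular
level sets are connected, and there are exactly two critical points. Reeb's
theorem completes the proof.
\end{proof}

\section{The spherical profile on arbitrary manifolds}

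We now come to the main construction.

\begin{theorem}[Spherical profile]\label{thm-main}
Let $M$ be a closed connected manifold of dimension $n\ge3$, and let
$0<\eps<\pi/2$. Then $M$ carries a smooth metric of volume $V$ whose
isoperimetric profile equals $I$, and for which an open subset of $M$ is
isometric to a ball of radius $\pi-\eps$ in $\Sp^n$.
\end{theorem}

The proof has three steps. In Step I we place the topology of $M$ in a region
$\Omega$ so that \eqref{iso} holds for all sets avoiding $\Omega$. In Step II we
make the metric flat on a connected set which is finely spread over $\Omega$. In
Step III we shear this flat set, so that a set of bounded perimeter has to
contain almost all or almost none of it.

\subsection{Step I: inserting the topology}

We use the following theorem of Lohkamp \cite{Lohkamp}. Let $(M,g)$ be a closed
manifold of dimension at least $3$, let $U\subset M$ be open, and let
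$q\in C^\infty(M)$ satisfy $q<\Scal_g$ on $U$ and $q=\Scal_g$ outside $U$. Then
there are metrics with $\Scal\le q$ which are arbitrarily $C^0$-close to $g$ and
equal to $g$ outside any given neighbourhood of $\bar U$.

\begin{proposition}\label{prop-A}
There are a metric $g$ of volume $V$ on $M$, a non-empty connected open set
$\Omega$ and $\ell>0$ such that, with $O:=\{\dist_g(\cdot,\Omega)<\ell\}$,
\begin{enumerate}[\rm(i)]
\item $M\setminus O$ contains an open set isometric to a ball of radius
$\pi-\eps$ in $\Sp^n$;
\item $\Scal_g<n(n-1)$ on $\bar O$;
\item every set avoiding $\Omega$ satisfies \eqref{iso}, with strict inequality
if it meets $O$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $g_1=g_X$ be a sheared metric on $\Sp^n$, where $X\not\equiv0$ has small
support inside a round ball $D$ of radius $\eps$ and away from the poles. Such
fields exist because $n-1\ge2$. A non-zero Killing field cannot vanish on an open
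set, so \eqref{scal} gives a point $p\in D$ with $\Scal_{g_1}(p)<n(n-1)$. Let
$r=d_{g_1}(p,\cdot)$. Choose $R>0$ such that $4R$ is less than the injectivity
radius at $p$ and $\{r\le4R\}\subset D\cap\{\Scal_{g_1}<n(n-1)\}$.

Let $\G$ consist of the metrics $h\ge g_1$ in a small $C^2$-neighbourhood of
$g_1$ which equal $g_1$ on $\{r\ge2R\}$. By Theorems \ref{thm-shear} and
\ref{thm-small}, there is $v_1\in(0,V/2]$ such that every $h\in\G$ satisfies
\eqref{iso} up to volume $v_1$, strictly for sets meeting $\{r<2R\}$.

Let $\Lambda$ be the maximum of $|\Delta_{g_1}r|$ on $\{R\le r\le2R\}$, and
choose $\sigma\in(0,R)$ with
\begin{equation}\label{sigma}
 \sigma^{-2}-\Lambda>2I'(v_1/2).
\end{equation}
Let $w\colon\Sp^n\to[0,1]$ be smooth, equal to $\exp(-1/(R+\sigma-r))$ on
$\{R\le r<R+\sigma\}$, and zero on $\{r\ge R+\sigma\}$. Put
$g_2=(1+sw)^{2/n}g_1$, with $s\in(0,1)$ so small that $g_2\in\G$ and
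$|\{r\ge R\}|_{g_2}<V$.

We claim that every $E\subset\{r\ge R\}$ satisfies \eqref{iso} for $g_2$,
strictly if $E$ meets $\{w>0\}$. Only the case $|E|_{g_2}>v_1$ needs proof, and
then $|E|_{g_1}>v_1/2$. On $\{r\ge R\}$ we have $-\partial_rw\ge\sigma^{-2}w$.
So, with all integrals taken for $g_1$,
\[
 \int_{\partial^*E}w\ge-\int_E\dv(w\nabla r)\ge(\sigma^{-2}-\Lambda)\int_Ew .
\]
Since $(1+x)^\alpha\ge1+x/2$ on $[0,1]$, Theorem \ref{thm-shear} and the
concavity of $I$ give
\begin{align*}
 P_{g_2}(E)&\ge I(|E|_{g_1})+\frac s2(\sigma^{-2}-\Lambda)\int_Ew,\\
 I(|E|_{g_2})&\le I(|E|_{g_1})+sI'(v_1/2)\int_Ew .
\end{align*}
The claim follows from \eqref{sigma}.

Now choose $0<R_1<R_2<R$ with $|\{r\ge R_1\}|_{g_2}<V$. The set $\{r\ge R_1\}$
is a closed disc. Embed it in $M$, and extend $g_2$ from it to a metric $g_3$ of
volume $V$ on $M$. Put
\[
 U=M\setminus\{r\ge R_1\},\qquad\Omega=M\setminus\{r\ge R\},\qquad
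 O=M\setminus\{r\ge R+\sigma\}.
\]
Let $\chi\ge0$ be smooth and positive exactly on $U$. For a large constant $L$,
the function $q=\Scal_{g_3}-L\chi$ is less than $n(n-1)$ on $\bar O$. Lohkamp's
theorem gives metrics which equal $g_2$ on $\{r\ge R_2\}$, satisfy (ii), and have
volume arbitrarily close to $V$. A $C^2$-small conformal change supported in the
fixed annulus $\{R_2<r<R\}$ makes the volume exactly $V$ and preserves (ii).

The resulting metric $g$ equals $g_2$ outside $\Omega$, so (i) and (iii) hold.
As $w$ is radial on $\{r\ge R\}$, the set $O$ is a distance neighbourhood of
$\Omega$.
\end{proof}

We fix $g$, $\Omega$, $\ell$ and $O$ for the rest of this section. A
\emph{modification} of $g$ is a metric which equals $g$ on $M\setminus\Omega$ and
has the same volume measure as $g$. We write $|E|$ for the common volume.
Properties (i) and (iii) of Proposition \ref{prop-A} hold for every modification.

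Let $v_0$ be given by Theorem \ref{thm-small} for $\G=\{g\}$ and $O$. A
modification $h$ is called \emph{admissible} if
\[
 P_h(E)>I(|E|)\quad\text{whenever $E$ meets $O$ and $|E|\le v_0$.}
\]
Thus $g$ is admissible, and every admissible metric satisfies \eqref{iso} for
all sets of volume at most $v_0$. The next two lemmas allow us to keep $v_0$
fixed while the metric changes.

\begin{lemma}\label{lem-collar}
Let $h_k$ be modifications such that $P_{h_k}(F)\ge c|F|^\alpha$ for
$|F|\le v_0$, with $c>0$ independent of $k$. Let $E_k$ be sets meeting $O$, with
$|E_k\cap O|\to0$ and $\inf_k|E_k|>0$. Then $P_{h_k}(E_k)>I(|E_k|)$ for large
$k$.
\end{lemma}

\begin{proof}
Suppose that $P_{h_k}(E_k)\le I(|E_k|)$. Then $E_k$ meets $\Omega$, by
Proposition \ref{prop-A}\,(iii). The function $d=\dist_g(\cdot,\Omega)$ is
$1$-Lipschitz for $h_k$, and $m(s)=|E_k\cap\{d<s\}|$ satisfies
$0<m\le|E_k\cap O|$ on $(0,\ell]$. The set $E_k\setminus\{d<s\}$ avoids $\Omega$.
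So for large $k$, \eqref{split} and the concavity of $I$ give
\[
 2m'\ge cm^\alpha+I(|E_k|-m)-I(|E_k|)\ge cm^\alpha-Cm\ge\frac c2\,m^\alpha
\]
almost everywhere on $(0,\ell)$, with $C$ independent of $k$. Hence
$|E_k\cap O|^{1/n}\ge c\ell/(4n)$, which fails for large $k$.
\end{proof}

\begin{lemma}\label{lem-persist}
Let $h$ be admissible, and let $(h_k)$ be a comparable sequence of modifications.
Assume that
\begin{enumerate}[\rm(a)]
\item $P_h(E)\le\liminf P_{h_k}(E_k)$ whenever $E_k\to E$ along a subsequence;
\item the family $\{h_k\}$ satisfies the conclusion of Lemma \ref{lem-blow}.
\end{enumerate}
Then $h_k$ is admissible for large $k$.
\end{lemma}

\begin{proof}
Otherwise, along a subsequence, Lemma \ref{lem-loc} gives sets $E_k$ meeting $O$
with $|E_k|\le v_0$, $P_{h_k}(E_k)\le I(|E_k|)$ and
$\diam E_k\le C|E_k|^{1/n}$. By (b), $\inf_k|E_k|>0$. We may assume that
$E_k\to E$. Then $|E|\le v_0$, and $P_h(E)\le I(|E|)$ by (a). As $h$ is
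admissible, $E$ avoids $O$. Hence $|E_k\cap O|\to0$. In view of \eqref{rough},
this contradicts Lemma \ref{lem-collar}.
\end{proof}

\subsection{Step II: flattening the metric}

\begin{proposition}\label{prop-flat}
There are admissible metrics $h_k$ converging uniformly to $g$, connected open
sets $U_k\subset\Omega$ and compact sets $K_k\subset U_k$ such that
\begin{enumerate}[\rm(i)]
\item there is a local isometry from $(U_k,h_k)$ into $\R^n$;
\item every measurable set $E$ with $\liminf_k|E\cap K_k|=0$ avoids $\Omega$.
\end{enumerate}
\end{proposition}

The proof uses logarithmic cut-off functions, as in the local flexibility lemma
of B\"ar and Hanke \cite{BH}. In addition, we have to preserve the volume
measure.

\begin{proof}
We first describe how to flatten a metric $h$ near a set $Z$ which is either a
point or an embedded arc. For a point, take normal coordinates $y$ and the flat
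metric $|\vd y|^2$. For an arc, take Fermi coordinates $(s,y)$ with respect to a
parallel frame of the normal bundle, and the flat metric
$(1-\kappa(s)\cdot y)^2\vd s^2+|\vd y|^2$, where $\kappa$ is the curvature vector
of the arc. In both cases the flat metric differs from $h$ by $O(|y|^2)$.

Pull this flat metric back by the map which changes only the last coordinate of
$y$, fixes the hypersurface where that coordinate vanishes, and matches the two
volume densities. The map is found by solving an ordinary differential equation,
and it is the identity up to $O(|y|^3)$. We obtain a flat metric $\bar h$ near
$Z$ with the same volume measure as $h$, and with
\[
 |\partial^j(\bar h-h)|\le C|y|^{2-j},\qquad j=0,1,2 .
\]
For an arc, $\bar h=h$ on every cross-section $\{s=\text{const}\}$ which lies in
an open set where $h$ is already flat.

Given $\tau\in(0,1)$, there are $\theta>0$ and a smooth function
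$\eta\colon[0,\infty)\to[0,1]$ with
\[
 \eta=1\text{ on }[0,2\theta],\qquad\eta=0\text{ on }[\tfrac12,\infty),\qquad
 x|\eta'(x)|+x^2|\eta''(x)|\le\tau .
\]
For small $r>0$, write $\eta$ for $\eta(|y|/r)$, put $B=h^{-1}(\bar h-h)$, and
define
\[
 h^{(r)}=\det(\id+\eta B)^{-1/n}\big(h+\eta(\bar h-h)\big).
\]
This metric has the volume measure of $h$. It equals $\bar h$ for
$|y|\le2\theta r$ and $h$ for $|y|\ge r/2$. Since $\det(\id+B)=1$, we have
\[
 \det(\id+\eta B)=1+\sum_{j\ge2}(\eta^j-\eta)\,e_j(B),
\]
where the $e_j$ are the elementary symmetric functions of the eigenvalues. So
the determinant is $1+O(r^2)$ in $C^2$. It follows that $h^{(r)}-h=O(r)$ in $C^1$
and
$\partial^2h^{(r)}=(1-\eta)\,\partial^2h+\eta\,\partial^2\bar h+O(\tau+r)$.
Scalar curvature is affine in the second derivatives of the metric, so
\begin{equation}\label{interp}
 \Scal_{h^{(r)}}=(1-\eta)\Scal_h+O(\tau+r).
\end{equation}
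The implied constants depend only on $h$ and $Z$. When $Z$ is a point, they are
uniform in that point.

We apply this construction twice. Choose $\delta>0$ such that
$\max\{\Scal_g,0\}\le n(n-1)-3\delta$ near $\bar O$. Let $\{p_i\}$ be a maximal
$2r$-separated subset of $\{x\colon\dist_g(x,M\setminus\Omega)\ge2r\}$, and
flatten $g$ at all the points $p_i$. Fix $\tau$, and hence $\theta$, so that for
small $r$, \eqref{interp} gives $\Scal\le n(n-1)-2\delta$ near $\bar O$. The
resulting modifications are tame and converge uniformly to $g$ as $r\to0$. By
Lemmas \ref{lem-blow} and \ref{lem-persist}, they are admissible for small $r$.

These metrics are flat on the balls $B_g(p_i,2\theta r)$. Let $K$ be the union
of the closed balls $\bar B_g(p_i,\theta r)$. The balls of radius $2r$ cover any
given compact subset of $\Omega$ when $r$ is small. Hence every weak-$*$ limit of
$1_K$ as $r\to0$ is at least $(\theta/2)^n$ on $\Omega$. This gives (ii) along
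any sequence $r\to0$.

Now fix a small $r$. As $\Omega$ is connected and $n\ge3$, there is a smooth
embedded arc $\Gamma\subset\Omega$ which meets the first and the last ball of $K$
in a radius, ending at their centres, and meets every other ball in a diameter.
Flatten the metric just constructed along $\Gamma$, with new parameters $\tau'$
and $r'$. For small $r'$ this does not change the metric near $K$, so nothing
happens at the ends of the arc. Fix $\tau'$ so that
$\Scal\le n(n-1)-\delta$ near $\bar O$ for small $r'$. The same two lemmas show
that the new metric is admissible for small $r'$, and it is arbitrarily
$C^0$-close to the previous one.

The new metric is flat near the contractible set $K\cup\Gamma$. A thin regular
neighbourhood $U$ of this set is flat and simply connected, so its developing map
is a local isometry into $\R^n$. Letting $r\to0$ along a sequence completes the
proof.
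\end{proof}

\subsection{Step III: shearing in all directions}

Let $A:=I(V/2)$ be the maximum of $I$.

\begin{proposition}\label{prop-hard}
Let $h$ be admissible, and let $U\subset\Omega$ be a connected open set with a
local isometry $(x_1,\dots,x_n)\colon(U,h)\to\R^n$. Let $K\subset U$ be compact
and $\delta>0$. Then there is an admissible metric $\hat h$ such that, for every
set $E$ with $P_{\hat h}(E)\le A$, there is a set $F$ with
\begin{equation}\label{hard}
 |E\triangle F|\le\delta,\qquad P_h(F)\le P_{\hat h}(E)+\delta,\qquad
 \min\{|K\cap F|,|K\setminus F|\}\le\delta .
\end{equation}
\end{proposition}

A single shear does not change the area of its own slices, so several directions
are needed. We place them on $n$ disjoint families of thin rods, and pass to the
limit with oscillating test fields, as in homogenization theory \cite{Tartar}.

\begin{proof}
Let $\partial_1,\dots,\partial_n$ be the frame dual to $\vd x_1,\dots,\vd x_n$ on
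$U$. Choose a connected open set $W$ with $K\subset W\Subset U$, and
$\zeta\in C_c^\infty(U)$ with $\zeta=1$ on $W$. Let $b_1,\dots,b_n$ be smooth
$1$-periodic functions on $\R$ with mean one and pairwise disjoint supports. For
$a>0$ put
\[
 \chi_i=\zeta\prod_{j\ne i}b_i(ax_j),\qquad i=1,\dots,n .
\]
The $\chi_i$ have pairwise disjoint compact supports, because for $i\ne i'$ there
is an index $j$ different from both. Also, $\partial_i\chi_i=0$ on $W$.

\emph{Choice of $a$.} We claim that for large $a$, every set $F$ with
$P_h(F)\le A$ and
\begin{equation}\label{rods}
 \Big|\int_F\chi_i\,\partial_i\psi\Big|\le\frac{2A}a\|\psi\|_\infty,\qquad
 \psi\in C_c^\infty(W),\ i=1,\dots,n,
\end{equation}
satisfies the last inequality in \eqref{hard}. Otherwise there are
counterexamples $F_a$ along a sequence $a\to\infty$, and we may assume that
$F_a\to F_\infty$. Since $\chi_i\to1$ weakly-$*$ on $W$, \eqref{rods} gives
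$\int_{F_\infty}\partial_i\psi=0$ for all $i$ and $\psi$. So $1_{F_\infty}$ is
constant on $W$, a contradiction. We fix such an $a$.

\emph{The metrics.} For each $i$ write $(y,t,z)=(x_i,x_{i+1},x_{i+2})$, with
indices modulo $n$. For $k\ge1$ put $H=-\frac ak\chi_i\cos(kz)$ and
\[
 X_i:=(\partial_zH)\,\partial_y-(\partial_yH)\,\partial_z
 =a\chi_i\sin(kz)\,\partial_y
 +\frac ak\cos(kz)\big((\partial_y\chi_i)\,\partial_z-(\partial_z\chi_i)\,\partial_y\big).
\]
The fields $X_i$ are divergence-free and have disjoint supports. They are bounded
uniformly in $k$ and tend to zero weakly-$*$ as $k\to\infty$. Define $h_k$ by
requiring that
\[
 T_kY:=Y+\sum_i\vd x_{i+1}(Y)\,X_i
\]
be an isometry from $h$ to $h_k$ on each tangent space. At every point at most
one term of the sum is non-zero, and $\vd x_{i+1}(X_i)=0$. So $T_k$ is unipotent,
and $(h_k)$ is a comparable sequence of modifications.

\emph{Admissibility.} Let $E_k\to F$ along a subsequence, and let $Y$ be a smooth
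field with $|Y|_h\le1$. Then $|T_kY|_{h_k}\le1$, and
\[
 \dv(T_kY)=\dv Y+\sum_iX_i\big(\vd x_{i+1}(Y)\big)\longrightarrow\dv Y
 \quad\text{weakly-$*$}.
\]
Hence \eqref{dual} gives
\begin{equation}\label{lsc}
 P_h(F)\le\liminf P_{h_k}(E_k),
\end{equation}
which is condition (a) of Lemma \ref{lem-persist}.

To check (b), note that the supports of the $\chi_i$ do not depend on $k$. A set
$E$ of sufficiently small diameter is therefore of one of two kinds. Either its
closure is disjoint from all these supports, or it is compactly contained in a
Euclidean coordinate ball which intersects only one of them. In the first case
$P_{h_k}(E)=P_h(E)$, and we use the admissibility of $h$. In the second case,
cutting off $H$ away from $E$ shows that $h_k$ agrees near $E$ with a sheared
metric on $\R^n$. Theorem \ref{thm-shear}\,(i) then gives
$P_{h_k}(E)\ge c_n|E|^\alpha>I(|E|)$. Thus $h_k$ is admissible for large $k$.

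\emph{Conclusion.} Suppose that no large $k$ makes $\hat h=h_k$ satisfy the
proposition. Then there are sets $E_k$ with $P_{h_k}(E_k)\le A$ for which no set
satisfies \eqref{hard}. Along a subsequence, $E_k\to F$. Given $i$ and
$\psi\in C_c^\infty(W)$, consider
\[
 Y_k=T_k\big(\psi\sin(kz)\,\partial_t\big)=\psi\sin(kz)\,(\partial_t+X_i),
 \qquad|Y_k|_{h_k}\le\|\psi\|_\infty .
\]
Since $\partial_y\chi_i=0$ on $W$,
\[
 \dv Y_k=\sin(kz)\,\partial_t\psi+a\sin^2(kz)\,\chi_i\,\partial_y\psi+O(1/k)
 \longrightarrow\frac a2\,\chi_i\,\partial_i\psi\quad\text{weakly-$*$}.
\]
By \eqref{dual}, $F$ satisfies \eqref{rods}, and $P_h(F)\le A$ by \eqref{lsc}. So
the last inequality in \eqref{hard} holds for $F$. The first two hold with
$E=E_k$ for large $k$, by $E_k\to F$ and \eqref{lsc}. This is a contradiction.
\end{proof}

We can now combine the three steps.

\begin{proof}[Proof of Theorem \ref{thm-main}]
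Take $h_k$, $U_k$ and $K_k$ from Proposition \ref{prop-flat}. Let $\hat h_k$ be
the metric given by Proposition \ref{prop-hard} for these data and $\delta=1/k$.
We claim that for some $k$, the metric $\hat h_k$ satisfies \eqref{iso} for all
sets.

Otherwise there are sets $E_k$ with
\begin{equation}\label{bad}
 P_{\hat h_k}(E_k)<I(|E_k|)\le A .
\end{equation}
Let $F_k$ be the corresponding sets in \eqref{hard}. Both \eqref{hard} and
\eqref{bad} are unchanged on passing to complements, so we may assume that
$|F_k\cap K_k|\le1/k$. Since $\hat h_k$ is admissible, $|E_k|>v_0$. By
Proposition \ref{prop-A}\,(iii), $E_k$ meets $\Omega$.

We have $P_{h_k}(F_k)\le I(|E_k|)+1/k$, and $h_k\to g$ uniformly. Along a
subsequence, $F_k$ and $E_k$ therefore converge to a set $E$ with
$P_g(E)\le I(|E|)$. Moreover,
\[
 |E\cap K_k|\le|E\triangle F_k|+1/k\longrightarrow0 .
\]
So $E$ avoids $\Omega$, by Proposition \ref{prop-flat}\,(ii). The strict
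inequality in Proposition \ref{prop-A}\,(iii) then shows that $E$ avoids $O$.
Hence $|E_k\cap O|\to0$. All admissible metrics satisfy the hypothesis of
Lemma~\ref{lem-collar} with $c=I(v_0)/v_0^\alpha$, so that lemma contradicts
\eqref{bad}. This proves the claim.

The metric so obtained has volume $V$ and profile at least $I$, and it contains a
round ball of radius $\pi-\eps>\pi/2$. The concentric balls of radius at most
$\pi/2$ and their complements give equality in \eqref{iso} at every volume.
\end{proof}

\section{Sobolev constants and topology}

By \eqref{PS}, the metrics of Theorem \ref{thm-main} inherit the sharp Sobolev
inequalities of the sphere.

\begin{corollary}\label{cor-sob}
Let $M$ be a closed connected manifold of dimension $n\ge3$, and let $\eps>0$.
There is a metric on $M$ of volume $V$ and diameter at least $\pi-\eps$ such
that, for all $u\in H^1(M)$ and $2<p\le2n/(n-2)$,
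\[
 \Big(\int_M|u|^p\,\vd\mu\Big)^{2/p}\le\int_Mu^2\,\vd\mu
 +\frac{p-2}n\int_M|\nabla u|^2\,\vd\mu ,
\]
and, whenever $\int_Mu^2\,\vd\mu=1$,
\[
 \int_Mu^2\log u^2\,\vd\mu\le\frac2n\int_M|\nabla u|^2\,\vd\mu .
\]
\end{corollary}

\begin{proof}
Both inequalities hold on $\Sp^n$, see \cite{Beckner}. They pass to the metric
of Theorem \ref{thm-main} by \eqref{PS}. The centre of the round ball is at
distance $\pi-\eps$ from the complement of that ball.
\end{proof}

\begin{remark}
Consider, for the unnormalized volume measure, the inequality
\[
 \|u\|_{2n/(n-2)}^2\le\mathsf A\,\|\nabla u\|_2^2+\mathsf B\,\|u\|_2^2 .
\]
On any closed manifold it requires $\mathsf A\ge4/(n(n-2)V^{2/n})$, which is the
Euclidean constant, and $\mathsf B\ge\vol(M,g)^{-2/n}$; see \cite{Hebey}. By
Corollary \ref{cor-sob}, every closed connected manifold of dimension $n\ge3$ has
a metric for which the inequality holds with both lower bounds at once.
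\end{remark}

\begin{corollary}\label{cor-diam}
Let $M$ be a closed connected manifold of dimension $n\ge3$ which is not
homeomorphic to $\Sp^n$. Then the set of diameters of the metrics on $M$ which
satisfy \eqref{Sob} is exactly $(0,\pi)$.
\end{corollary}

\begin{proof}
The diameter is at most $\pi$ by \cite{BL}, and it differs from $\pi$ by Theorem
\ref{thm-diam}\,(ii). Corollary \ref{cor-sob} gives diameters arbitrarily close
to $\pi$, and \eqref{Sob} is preserved when the metric is scaled down.
\end{proof}

\begin{remark}
Corollary \ref{cor-diam} shows that one cannot take $\eps=0$ in \eqref{main}. We
do not know whether the value $\pi$ is attained on an exotic sphere. In dimension
two there is no analogue of Theorem \ref{thm-diam}\,(i). Indeed, if a metric of
area $4\pi$ on $\Sp^2$ has the round profile, then small geodesic discs show that
its Gauss curvature is at most $1$, and the Gauss--Bonnet formula forces it to
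equal $1$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{ALLSW} K. Akutagawa, M. Lai, C. Li, H. Seshadri and Z. Wang,
\emph{The optimal diameter estimate for positive Yamabe metrics},
arXiv:2609.26455.

\bibitem{Aubin} T. Aubin, \emph{\'Equations diff\'erentielles non lin\'eaires et
probl\`eme de Yamabe concernant la courbure scalaire}, J. Math. Pures Appl.
\textbf{55} (1976), 269--296.

\bibitem{BL} D. Bakry and M. Ledoux, \emph{Sobolev inequalities and Myers's
diameter theorem for an abstract Markov generator}, Duke Math. J. \textbf{85}
(1996), 253--270.

\bibitem{BH} C. B\"ar and B. Hanke, \emph{Local flexibility for open partial
differential relations}, Comm. Pure Appl. Math. \textbf{75} (2022), 1377--1415.

\bibitem{Beckner} W. Beckner, \emph{Sharp Sobolev inequalities on the sphere and
the Moser--Trudinger inequality}, Ann. of Math. \textbf{138} (1993), 213--242.

\bibitem{BM} P. B\'erard and D. Meyer, \emph{In\'egalit\'es isop\'erim\'etriques
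et applications}, Ann. Sci. \'Ecole Norm. Sup. \textbf{15} (1982), 513--541.

\bibitem{Cheng} S.-Y. Cheng, \emph{Eigenvalue comparison theorems and its
geometric applications}, Math. Z. \textbf{143} (1975), 289--297.

\bibitem{CD} B. Colbois and J. Dodziuk, \emph{Riemannian metrics with large
$\lambda_1$}, Proc. Amer. Math. Soc. \textbf{122} (1994), 905--906.

\bibitem{Druet} O. Druet, \emph{Sharp local isoperimetric inequalities involving
the scalar curvature}, Proc. Amer. Math. Soc. \textbf{130} (2002), 2351--2361.

\bibitem{GNP} R. Grimaldi, S. Nardulli and P. Pansu, \emph{Differentiability of
the isoperimetric profile and topology of analytic Riemannian manifolds},
arXiv:1207.5616.

\bibitem{Gromov} M. Gromov, \emph{Metric structures for Riemannian and
non-Riemannian spaces}, Birkh\"auser, Boston, 1999, Appendix C.

\bibitem{Hebey} E. Hebey, \emph{Nonlinear analysis on manifolds: Sobolev spaces
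and inequalities}, Courant Lecture Notes in Mathematics, vol.~5, New York, 1999.

\bibitem{Ilias} S. Ilias, \emph{Constantes explicites pour les in\'egalit\'es de
Sobolev sur les vari\'et\'es riemanniennes compactes}, Ann. Inst. Fourier
\textbf{33} (1983), no.~2, 151--165.

\bibitem{Ledoux} M. Ledoux, \emph{The geometry of Markov diffusion generators},
Ann. Fac. Sci. Toulouse Math. (6) \textbf{9} (2000), 305--366.

\bibitem{Lohkamp} J. Lohkamp, \emph{Scalar curvature and hammocks}, Math. Ann.
\textbf{313} (1999), 385--407.

\bibitem{Maggi} F. Maggi, \emph{Sets of finite perimeter and geometric
variational problems}, Cambridge University Press, Cambridge, 2012.

\bibitem{MHH} F. Morgan, S. Howe and N. Harman, \emph{Steiner and Schwarz
symmetrization in warped products and fiber bundles with density}, Rev. Mat.
Iberoam. \textbf{27} (2011), 909--918.

\bibitem{PS} P. Papasoglu and E. Swenson, \emph{A sphere hard to cut},
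arXiv:1509.02307.

\bibitem{Tartar} L. Tartar, \emph{The general theory of homogenization},
Springer, Berlin, 2009.

\end{thebibliography}
\end{document}
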